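\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The critical NLS with vanishing dissipation]{The critical nonlinear Schr\"odinger equation with vanishing dissipation: continuation beyond collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
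We determine the limit $\delta\to0$ of
$$ i\partial_tu+\Delta u+|u|^{4/d}u+i\delta D(u)=0 $$
beyond a pseudo-conformal blow-up of the equation with $\delta=0$. For the minimal mass solution and a nonlinear damping $D$ that is at least mass-critical and is energy-subcritical, we prove in every dimension the continuation law predicted by Fibich and Klein. The core expands faster than it collapsed, by a universal factor ($1.614$ for critical damping), and every phase occurs along some sequence $\delta\to0$. For $d=1,2$ we also treat viscosity and Bourgain--Wang solutions with several separated blow-up points, and we compute the outgoing phases up to $o(1)$. In particular, the inviscid limit of the complex Ginzburg--Landau equation can fail to exist for Schwartz data, and all its accumulation points can have more energy than the initial datum. The proofs use modulation theory, a weighted energy inequality and a monotonicity property of the conformal invariant.
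\end{abstract}

\maketitle

\section{Introduction}

The mass-critical Schr\"odinger equation
\begin{equation}\label{NLS}
 i\partial_tu+\Delta u+f(u)=0\quad\text{on }\R^d,\qquad f(u)=|u|^pu,\quad p=4/d,
\end{equation}
describes for $d=2$ the self-focusing of a laser beam in a Kerr medium. It conserves the mass $\|u\|_2^2$ and the energy $E(u)=\frac12\|\nabla u\|_2^2-\frac1{p+2}\|u\|_{p+2}^{p+2}$. Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^{p+1}=0$. Solutions in $H^1$ with $\|u\|_2<\|Q\|_2$ are global \cite{W83}. Those of mass $\|Q\|_2^2$ which blow up in finite time are, up to symmetries \cite{M93},
\begin{equation}\label{S}
 S_{\alpha,x_0,\theta}(t,x)=\frac{1}{(\alpha|t|)^{d/2}}\,Q\Big(\frac{x-x_0}{\alpha|t|}\Big)\exp\Big(i\theta-\frac{i}{\alpha^2t}+\frac{i|x-x_0|^2}{4t}\Big).
\end{equation}
For $t<0$ this bubble collapses with speed $\alpha>0$, and for $t>0$ it expands with the same speed.

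\medskip

In a real medium the collapse is arrested by effects that \eqref{NLS} neglects, such as multiphoton absorption. We therefore consider
\begin{equation}\label{damped}
 i\partial_tu+\Delta u+f(u)+i\delta D(u)=0,\qquad D(u)=-\nu\Delta u+\mu g(u),\quad g(u)=|u|^qu,
\end{equation}
with small $\delta>0$ in one of the cases
$$ \text{(A)}\quad q=p,\quad \mu,\nu\ge0,\quad \mu+\nu>0;\qquad\qquad \text{(B)}\quad q>p,\quad \mu>0,\quad\nu=0. $$
Case (A) is the complex Ginzburg--Landau equation and contains two-photon absorption ($d=q=2$, $\nu=0$). Case (B) models absorption of higher order. Fibich \cite{F01} proposed to continue solutions of \eqref{NLS} beyond their singularities by letting $\delta\to0$, in analogy with the vanishing viscosity method for conservation laws.

\medskip

We first recall what is known about this question. Global existence for nonlinear damping is studied in \cite{PSS,AS,Dar}, but those results do not identify the limit after the blow-up time. The rigorous continuations of \eqref{S} that we know of come from conservative approximations. Merle \cite{M92a} showed that slightly lowering the mass leads to a bubble which expands with the same speed and an arbitrary phase. Merle, Rapha\"el and Szeftel \cite{MRS} extended this to radial Bourgain--Wang solutions. Vanishing saturation was studied in \cite{M92b} and, for the critical KdV equation, in \cite{Lan}.

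For dissipative approximations, Fibich and Klein \cite{FK11} used the formal modulation theory of \cite{FP,F01} to predict a different law. For critical damping, $S_{\alpha,0,0}$ should be continued by $S_{\kappa\alpha,0,\theta}$, where $\kappa\approx1.614$ is given by Airy functions and every $\theta$ occurs along some sequence $\delta\to0$. They also considered the Ginzburg--Landau equation, and in \cite{FK12} other powers $q$. As they stress in \cite{FK12}, their derivation rests on asymptotics and simulations, and we know of no proof. The loss of phase has been observed experimentally \cite{Shim}. Further numerical studies of collapse with vanishing dissipation are \cite{EM,Ruf}.

\medskip

In this paper we prove the prediction and extend it to solutions with radiation and with several bubbles. Put $n=dq/2-2\ge0$, so that $n=0$ in case (A). The constant $\kappa$ comes from the initial value problem
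\begin{equation}\label{ODE}
 a''+Ba=0,\qquad B'=a^n,\qquad a(0)=B(0)=0,\quad a'(0)=1,
\end{equation}
a rescaled form of the reduced equations in \cite{FK11,FK12}. As long as $a>0$, the function $B$ increases and $a$ is concave. Hence $a$ has a first positive zero $\sigma_*$. From $(a'^2+Ba^2)'=a^{n+2}$ we get
$$ \kappa:=-a'(\sigma_*)=\Big(1+\int_0^{\sigma_*}a^{n+2}\,d\sigma\Big)^{1/2}>1 . $$

Let $d\in\{1,2\}$. Fix distinct points $x_1,\dots,x_K$ and a function $z^*\in\bigcap_jH^j$ that vanishes to infinite order at each $x_k$. The choice $z^*=0$ is allowed. Let $z$ solve \eqref{NLS} with $z(0)=z^*$. We write $O(|t|^\infty)$ for a quantity that is $O(|t|^N)$ for every $N$, and $\T=\R/2\pi\mathbb Z$.

\begin{prop}\label{prop:BW}
Let $\alpha\in(0,\infty)^K$. There is $T>0$ such that for each $\theta\in\T^K$ and each sign, \eqref{NLS} has exactly one $H^1$-solution $u^\pm_{\alpha,\theta}$ on $0<\pm t\le T$ with
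\begin{equation}\label{BW}
 \Big\|u^\pm_{\alpha,\theta}(t)-z(t)-\sum_{k=1}^KS_{\alpha_k,x_k,\theta_k}(t)\Big\|_{H^1}=O(|t|^\infty).
\end{equation}
The same estimate holds in every $H^j$, uniformly in $\theta$, and the solution depends continuously on $\theta$.
\end{prop}

Such solutions go back to Merle \cite{M90} ($z^*=0$) and Bourgain and Wang \cite{BW} ($K=1$); see \cite{RSZ} for the general case. We include a proof because we need the stability estimate that comes with it. If $K\ge2$, our main result requires that for some $\eta\in(0,\frac14)$
\begin{equation}\label{sep}
 |\alpha_j^{-1}-\alpha_k^{-1}|<\eta\,|x_j-x_k|\qquad(j\ne k).
\end{equation}
This holds, for instance, for equal speeds. With $\ip uv=\Re\int u\bar v$ we set
\begin{equation}\label{epsk}
 c_D=\frac{8\ip{D(Q)}Q}{\|yQ\|_2^2},\qquad \eps_k=(c_D\alpha_k^n\delta)^{1/(n+3)} .
\end{equation}

\begin{thm}\label{thm:main}
Let $d\in\{1,2\}$ and assume (A) or (B), as well as \eqref{sep}. Let $T>0$ be such that $z$ exists on $[-T,T]$, $u^-_{\alpha,\theta}$ exists on $[-T,0)$ and all $u^+_{\kappa\alpha,\theta'}$, $\theta'\in\T^K$, exist on $(0,T]$. Let $u^\delta$ solve \eqref{damped} with $u^\delta(-T)=u^-_{\alpha,\theta}(-T)$. Then $u^\delta$ exists on $[-T,T]$ for small $\delta$, and the following holds as $\delta\to0$.
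\begin{itemize}
\item[(i)] $u^\delta\to u^-_{\alpha,\theta}$ in $H^1$, locally uniformly on $[-T,0)$.
\item[(ii)] There is $\omega\in\R^K$, with $\omega=0$ in case (B), such that
$$ u^\delta-u^+_{\kappa\alpha,\theta^\delta}\to0,\qquad\text{where}\quad\theta^\delta_k=\theta_k+\frac{\sigma_*}{\eps_k}+\omega_k, $$
in $H^1$, locally uniformly on $(0,T]$.
\item[(iii)] The accumulation points of $u^\delta$ on $(0,T]$ are exactly the solutions $u^+_{\kappa\alpha,\theta'}$ with $\theta'\in\theta+\omega+\mathcal G$. Here $\mathcal G$ is the closure in $\T^K$ of the line spanned by $(\alpha_k^{-n/(n+3)})_{k=1}^K$. In particular, $u^\delta$ does not converge.
\end{itemize}
\end{thm}

\begin{remark}
\begin{itemize}
\item[(i)] For $K=1$ and $z^*=0$ we have $u^\pm_{\alpha,\theta}=S_{\alpha,x_1,\theta}$, and $T$ is arbitrary. In case (A), \eqref{ODE} is Airy's equation $a''+\sigma a=0$, so that $\sigma_*\approx2.666$ and $\kappa\approx1.614$. This is the law of \cite{FK11}. The constant is the same for damping and for viscosity.
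\item[(ii)] By \eqref{BW}, $u^\pm_{\alpha,\theta}$ has mass $\|z^*\|_2^2+K\|Q\|_2^2$ and energy $E(z^*)+\frac18\|yQ\|_2^2\sum\alpha_k^2$. So no mass is lost in the limit, whereas the energy \emph{increases} at $t=0$ by $\frac18(\kappa^2-1)\|yQ\|_2^2\sum\alpha_k^2$.
\item[(iii)] If $z^*\neq0$, no two accumulation points differ by a constant phase factor, since all of them have the same radiation.
\item[(iv)] In case (A), $\mathcal G$ is the diagonal circle. Each phase is lost, but the phase differences between the bubbles converge, even if their speeds differ. If moreover $z^*=0$, then $|u^\delta|$ converges. In case (B), $\mathcal G=\T^K$ whenever the numbers $\alpha_k^{-n/(n+3)}$ are rationally independent.
\end{itemize}
\end{remark}

In higher dimensions $f$ is not smooth. For the minimal mass solution, a different argument still gives the predicted law.

\begin{thm}\label{thm:high}
Let $d\ge3$, $D(u)=|u|^qu$ with $\frac4d\le q<\frac4{d-2}$, and $\alpha,T>0$. For small $\delta$ the solution $u^\delta$ of \eqref{damped} with $u^\delta(-T)=S_{\alpha,0,0}(-T)$ exists on $[-T,T]$. There is a continuous real function $\theta^\delta=(\sigma_*+o(1))(c_D\alpha^n\delta)^{-1/(n+3)}$ such that, locally uniformly in $H^1$,
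$$ u^\delta\to S_{\alpha,0,0}\ \text{ on }[-T,0),\qquad u^\delta-S_{\kappa\alpha,0,\theta^\delta}\to0\ \text{ on }(0,T]. $$
Hence the accumulation points on $(0,T]$ are exactly the $S_{\kappa\alpha,0,\theta}$ with $\theta\in\T$.
\end{thm}

Our main tool for Theorem~\ref{thm:main} is the energy--virial functional of Rapha\"el and Szeftel \cite{RS}, which was adapted to several bubbles in \cite{SZ,RSZ} under conditions similar to \eqref{sep}. Those papers integrate away from the singularity. We also have to integrate towards it and through the bounce, and for this we need the explicit growth rates in Lemma~\ref{lem:energy}. We do not know whether \eqref{sep} can be removed. Viscosity and radiation for $d\ge3$, powers $q<4/d$ and log-log blow-up are not treated here.

\section{Proof of Proposition~\ref{prop:BW}}

\subsection{Preliminaries}
Let $\Lambda=\frac d2+y\cdot\nabla$, let $f'$ be the real derivative of $f$, and put
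$$ L\psi=-\Delta\psi+\psi-f'(Q)\psi=L_+\Re\psi+iL_-\Im\psi . $$
The following facts hold in all dimensions, see \cite{W85,Kw,RS,LMR}. Let $\mathcal Y$ be the class of smooth functions whose derivatives of all orders are $O(e^{-|y|/2})$. For radial real $F\in\mathcal Y$, the equation $L_+\psi=F$ has a radial solution in $\mathcal Y$, and so does $L_-\psi=F$ if $F\perp Q$. Define $\rho$ by $L_+\rho=\frac14|y|^2Q$. Then
\begin{gather*}
 L_-Q=0,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,\quad L_-(yQ)=-2\nabla Q,\\
 L_-(|y|^2Q)=-4\Lambda Q,\qquad \ip\rho Q=\tfrac18\|yQ\|_2^2 .
\end{gather*}
Let $\cN$ be the real span of the $2d+4$ functions in
$$ \cN_0=\{Q,i\partial_jQ\},\quad\cN_1=\{i\Lambda Q,y_jQ\},\quad\cN_2=\{|y|^2Q\},\quad\cN_3=\{i\rho\}. $$
The map $\varphi\mapsto L(i\varphi)$ annihilates $\cN_0$ and sends $\cN_l$ into the span of $\cN_{l-1}$. The form $\ip{\cdot}{i\,\cdot}$ is nondegenerate on $\cN$. Finally, for some $c_0\in(0,1)$,
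\begin{equation}\label{coer}
 \ip{L\psi}\psi\ge c_0\|\psi\|_{H^1}^2-C\sum_{\varphi\in\{Q,\,y_jQ,\,|y|^2Q,\,i\rho\}}\ip\psi\varphi^2 .
\end{equation}

Given time-dependent parameters $\lambda>0$, $\xi,v\in\R^d$ and $\phi,b\in\R$, define the unitary map
$$ (\cT\psi)(x)=\lambda^{-d/2}e^{i\Theta(y)}\psi(y),\qquad y=\frac{x-\xi}\lambda,\qquad\Theta=\phi+v\cdot y-\frac b4|y|^2 . $$
With $\partial_s=\lambda^2\partial_t$ and any real function $\beta(t)$, the chain rule gives
\begin{equation}\label{frame}
 \lambda^2\cT^{-1}(i\partial_t+\Delta)\cT=i\partial_s+\Delta-1+\tfrac\beta4|y|^2+\cM ,
\end{equation}
where $\cM=-ie_1\Lambda-ie_2\cdot\nabla-e_3-e_4\cdot y+\frac14e_5|y|^2$ and
\begin{gather*}
 e_1=\frac{\lambda_s}\lambda+b,\qquad e_2=\frac{\xi_s}\lambda-2v,\qquad e_3=\phi_s-1-|v|^2-e_2\cdot v,\\
 e_4=v_s+bv-e_1v+\tfrac b2e_2,\qquad e_5=b_s+b^2-2be_1-\beta .
\end{gather*}
The bubble \eqref{S} equals $\cT Q$ for $\lambda=\alpha|t|$, $\xi=x_0$, $v=0$, $\phi=\theta-1/(\alpha^2t)$, $b=-\alpha^2t$. For these parameters $\cM=0$ if $\beta=0$.

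From now until Section~\ref{sec:high} we assume $d\le2$, so that $f$ is a polynomial in $u$ and $\bar u$. Put $q_*=\infty$ if $d=1$ and $q_*=2q$ if $d=2$, and let $X(I)=C(I;H^1)\cap L^{q_*}(I;L^\infty)$. For $I=[t_1,t_2]\subset[-T,T]$ and $\nu'\ge0$ we have
\begin{equation}\label{Str}
 \|r\|_{X(I)}\lesssim\|r(t_1)\|_{H^1}+\|ir_t+(1-i\nu')\Delta r\|_{L^1(I;H^1)},
\end{equation}
uniformly in $\nu'$. This follows from Strichartz' and Sobolev's inequalities \cite{Caz}, since the heat semigroup is a contraction on $H^1$ and on $L^\infty$. Hence \eqref{damped} is locally well-posed in $H^1$, and solutions continue as long as they are bounded there.

\subsection{An energy inequality}
Let $\eps\ge0$ and $m=|t|+\eps$. On a time interval where $0<m\le m_0$, consider $K$ sets of $C^1$ parameters, each with its own derivative $\partial_s=\lambda_k^2\partial_t$, such that
\begin{equation}\label{H}
\begin{gathered}
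 \lambda_k\sim m,\qquad|b_k|+|v_k|+|\xi_k-x_k|\lesssim m,\\
 |e_{1,k}|+|\partial_s\xi_k/\lambda_k|+|\partial_s\phi_k-1|+|\partial_sb_k|+|\partial_sv_k|\lesssim m^2 .
\end{gathered}
\end{equation}
Put $V_k=f'(\cT_kQ)$, $V=\sum V_k$ and
$$ \|r\|_*^2=\|\nabla r\|_2^2+m^{-2}\|r\|_2^2,\qquad\Pi^2=m^{-2}\sum_{k,l}\sum_{\varphi\in\cN_l}\ip r{\cT_k\varphi}^2 . $$

\begin{lem}\label{lem:energy}
If $m_0$ is small, there is a time-dependent quadratic form $J$ with $\|r\|_*^2\lesssim J(r)+C\Pi^2$ and $|J(r)|\lesssim\|r\|_*^2$ which has the following property. If
\begin{equation}\label{lin}
 ir_t+(1-i\nu')\Delta r+Vr=G,\qquad0\le\nu'\le m^2,
\end{equation}
then $\frac d{dt}J\lesssim m^{-1}\|r\|_*^2+\|r\|_*\|G\|_*$. If \eqref{sep} holds, there is $\eta_1>0$ such that
\begin{equation}\label{sharp}
 \frac{dJ}{dt}\le C\|r\|_*\|G\|_*+\begin{cases}2(1+\eta)J/|t|,&t<0,\\2\eta J/t,&t>0,\end{cases}
\end{equation}
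whenever $\Pi=0$ and, for some $\bar\kappa\ge1$ and all $k$,
\begin{equation}\label{H2}
 \Big|\frac{\lambda_k}{\bar\kappa\alpha_k|t|}-1\Big|+\Big|\frac{t\dot\lambda_k}{\lambda_k}-1\Big|\le\eta_1 .
\end{equation}
\end{lem}

\begin{proof}
Choose a smooth function $w_0\sim1$ with bounded gradient which equals $1/\alpha_k$ on a small ball around $x_k$. Under \eqref{sep}, Lipschitz extension and mollification allow us to take $\eta_0:=\|\nabla w_0\|_\infty<\eta$. Let $0\le\chi_k\le1$ be cut-offs supported in these disjoint balls and equal to $1$ near $x_k$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. For large $R$ define
\begin{gather*}
 w=\sum_k\frac{\chi_k}{\lambda_k}+\Big(1-\sum_k\chi_k\Big)\frac{\alpha_1w_0}{\lambda_1},\qquad Y(y)=y\,\chi\Big(\frac{\log|y|}{2\log R}\Big),\qquad W=\sum_k\frac{b_k}{2\lambda_k}Y(y_k),\\
 j=\Im(\bar r\nabla r),\qquad\mathsf e=|\nabla r|^2+w^2|r|^2,\qquad J=\int\mathsf e-\ip{Vr}r+2\int W\cdot j .
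\end{gather*}
In this proof, $o(1)$ is a quantity that becomes arbitrarily small if we first choose $R$ large and then $m_0$ and $\eta_1$ small. We have $Y(y)=y$ for $|y|\le R$ and $Y(y)=0$ for $|y|\ge R^2$. The matrix $\nabla Y$ is symmetric with $-o(1)\le\nabla Y\le1$, and $\Delta\operatorname{div}Y=o(1)$. Moreover $w\sim m^{-1}$ and $|W|+m|W_t|\le C_R$, so $\int W\cdot j=o(1)\|r\|_*^2$.

Apply \eqref{coer} to $\chi(|y|/R)\cT_k^{-1}r$. The errors from the cut-off and from $\nabla\Theta_k$ have relative size $O(R^{-1}+Rm)$. Summing over $k$ gives, with $\Omega=\{x:|y_k|\ge R\text{ for all }k\}$,
\begin{equation}\label{IMS}
 J\ge\int_\Omega\mathsf e+c_0\int_{\R^d\setminus\Omega}\mathsf e-o(1)\|r\|_*^2-C\Pi^2 .
\end{equation}
This proves the bounds on $J$.

Since \eqref{lin} is linear with bounded smooth coefficients, we may assume by approximation that $r$ is smooth in $x$. The term $G$ contributes $O(\|r\|_*\|G\|_*)$ to $dJ/dt$. The viscosity contributes at most
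$$ -2\nu'\|\Delta r\|_2^2+C_R\nu'm^{-1}\|r\|_*\|\Delta r\|_2\le C_R\|r\|_*^2 . $$
For $G=0$ and $\nu'=0$, the local laws for mass and momentum give, with $\mathrm D=\partial_t-2W\cdot\nabla$,
\begin{align*}
 \frac{dJ}{dt}={}&2\int ww_t|r|^2+4\int w\nabla w\cdot j+2\int W_t\cdot j+4\int\nabla W(\nabla r,\nabla r)\\
 &-\int\Delta\operatorname{div}W\,|r|^2-\ip{(\mathrm DV)r}r+2\ip{w^2iVr}r .
\end{align*}
Here $A(\nabla r,\nabla r)=\sum A_{ll'}\Re(\partial_lr\,\partial_{l'}\bar r)$ for a matrix $A$. Put $h_k=b_k/\lambda_k^2$. Near $x_k$, \eqref{H} yields
$$ \mathrm Dy_k=h_k(y_k-Y(y_k))+O(\langle y_k\rangle),\qquad\mathrm D\Theta_k=\lambda_k^{-2}+O(\langle y_k\rangle^2),\qquad-\dot\lambda_k/\lambda_k=h_k+O(1). $$
Away from $x_k$, $V_k$ and its derivatives are $O(m^\infty)$. Now $V_k=\lambda_k^{-2}e^{i\Theta_k}f'(Q(y_k))e^{-i\Theta_k}$ and $\ip{[i,V_k]r}r=2\ip{iV_kr}r$. So the leading part of $\mathrm D\Theta_k$ cancels the last term in $dJ/dt$, and we obtain
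\begin{align*}
 \frac{dJ}{dt}={}&2\int ww_t|r|^2+2\sum_kh_k\Big(\int\nabla Y(y_k)(\nabla r,\nabla r)-\ip{V_kr}r\Big)\\
 &+4\int w\nabla w\cdot j+\frac{o(1)}m\|r\|_*^2 .
\end{align*}
This gives the first estimate for $dJ/dt$.

Under \eqref{H2}, both $h_k$ and $w_t/w$ equal $-(1+o(1))/t$, and $|\nabla w|\le(\eta_0+o(1))/|t|$. Also, $\nabla w$ vanishes outside $\Omega$. Hence
$$ \frac{dJ}{dt}\le-\frac2tJ+\frac2t\int A(\nabla r,\nabla r)+\frac{2\eta_0}{|t|}\int_\Omega\mathsf e+\frac{o(1)}{|t|}\|r\|_*^2,\qquad A=\mathrm{Id}-\sum_k\nabla Y(y_k). $$
The matrix $A$ vanishes outside $\Omega$, and $0\le A\le1+o(1)$. For $t<0$ we drop its term. For $t>0$ we bound its integral by $(1+o(1))\int_\Omega\mathsf e$. Then \eqref{sharp} follows from \eqref{IMS} and $\eta_0<\eta$.
\end{proof}

\subsection{Linear estimates}
Write $S_k=S_{\alpha_k,x_k,\theta_k}$. We call $Z$ \emph{flat} if it is bounded in every $H^j$ for $0<\pm t\le T$ and all its spatial derivatives are $O((|t|+|x-x_k|)^N)$ for all $N$ and $k$. By \eqref{NLS}, all space-time derivatives of $z$ vanish at $(0,x_k)$, so $z$ is flat.

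\begin{lem}\label{lem:lin}
Let $U=Z+\sum S_k$ with $Z$ flat. There is $M$ such that for $0<\tau\le\frac12$, $I=[t_1,t_2]\subset\{\tau\le\pm t\le T\}$ and $0\le\nu'\le\tau^4$,
$$ \|r\|_{X(I)}\le\tau^{-M}\big(\|r(t_1)\|_{H^1}+\|G\|_{L^1(I;H^1)}\big),\qquad G:=ir_t+(1-i\nu')\Delta r+f'(U)r. $$
\end{lem}

\begin{proof}
For $|t|\ge m_0$ the $H^1$-norm is controlled by Gronwall's lemma. For $|t|\le m_0$ we use Lemma~\ref{lem:energy} with $\eps=0$ and the parameters of the $S_k$. We have $f'(U)=V+f'(Z)+O(|t|^\infty)$ in $W^{1,\infty}$, so $\|(f'(U)-V)r\|_*\lesssim\|r\|_*$. By \eqref{frame} and flatness, for $\varphi\in\cN$,
$$ \frac d{dt}\ip r{\cT_k\varphi}=\lambda_k^{-2}\ip r{\cT_kL(i\varphi)}+O(\|G\|_2+t^2\|r\|_2). $$
Therefore, for large $C_1$, the quantity
$$ \mathcal K=J+C_1\sum_{k,l}\sum_{\varphi\in\cN_l}|t|^{2l-8}\ip r{\cT_k\varphi}^2 $$
satisfies $\mathcal K\gtrsim\|r\|_*^2$ and $\dot{\mathcal K}\lesssim|t|^{-1}\mathcal K+t^{-4}\mathcal K^{1/2}\|G\|_{H^1}$. Gronwall's lemma gives the bound in $C(I;H^1)$. The full bound follows from \eqref{Str}, since $\|f'(U)r\|_{H^1}\lesssim\tau^{-3}\|r\|_{H^1}$.
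\end{proof}

Put $N_U(r)=f(U+r)-f(U)-f'(U)r$. After enlarging $M$, we have on the unit ball of $X(I)$
\begin{equation}\label{quad}
 \|N_U(r)-N_U(\tilde r)\|_{L^1(I;H^1)}\le\tau^{-M}(\|r\|_{X(I)}+\|\tilde r\|_{X(I)})\|r-\tilde r\|_{X(I)} .
\end{equation}

\subsection{Existence and regularity}
By the symmetry $u\mapsto\bar u(-t)$ it suffices to consider $t>0$. The function $U=z+\sum S_k$ solves \eqref{NLS} up to an error $F=O(t^\infty)$ in every $H^j$. We solve $ir_t+\Delta r+f'(U)r=G$ with $G=-F-N_U(r)$ and zero data at $t=0$. Splitting $G$ dyadically in time, Lemma~\ref{lem:lin} gives
$$ \|r\|_{X((0,t])}\lesssim\sum_{l\ge0}(2^{-l}t)^{-M}\|G\|_{L^1([2^{-l-1}t,2^{-l}t];H^1)} . $$
By \eqref{quad}, a bound $t^N$ for the argument of $N_U$ in $X((0,t])$ thus gives a bound $Ct^{2N-2M}$ for the solution, and similarly for differences. For $N=2M+1$ and small $T$, the contraction principle yields a fixed point. Iterating the estimate shows $\|r\|_{X((0,t])}=O(t^\infty)$.

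For higher regularity, write $ir_t+\Delta r+f(z+r)-f(z)=-F+H$. Every monomial of $H$ contains a bubble and a factor $r$ or $\bar r$. Suppose $r=O(t^\infty)$ in $H^j$ for some $j\in\{1,\frac32,2,\dots\}$. Then $\langle x\rangle^2H=O(t^\infty)$ in $L^2((0,t);H^j)$. The dual form of the local smoothing estimate \cite{CS} states that
$$ \Big\|\int_0^te^{i(t-t')\Delta}H\,dt'\Big\|_{H^{j+1/2}}\lesssim\|\langle x\rangle^2H\|_{L^2((0,t);H^j)} . $$
Moreover $\|f(z+r)-f(z)\|_{H^{j+1/2}}\lesssim(1+\|r\|_\infty^p)\|r\|_{H^{j+1/2}}$. The usual persistence of regularity in Duhamel's formula, with Gronwall's lemma, gives $r=O(t^\infty)$ in $H^{j+1/2}$. By induction this holds in every $H^j$. All constants are independent of $\theta$.

\subsection{Stability and uniqueness}

\begin{lem}\label{lem:stab}
Let $u^\pm$ be one of the solutions just constructed, and assume that it and $z$ exist for $0<\pm t\le T$. There is $M$ with the following property. Let $\tau$ and $I$ be as in Lemma~\ref{lem:lin}, and let $u$ solve \eqref{damped} with $\delta\ge0$ and
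$$ \delta_1:=\|u(t_1)-u^\pm(t_1)\|_{H^1}+\delta\le\tau^{2M}. $$
Then $u$ exists on $I$ and $\|u-u^\pm\|_{X(I)}\le\tau^{-M}\delta_1$.
\end{lem}

\begin{proof}
The function $u^\pm-\sum S_k$ is flat. Apply Lemma~\ref{lem:lin} to $h=u-u^\pm$ with $U=u^\pm$, $\nu'=\delta\nu$ and
$$ G=-N_U(h)+i\delta\nu\Delta U-i\delta\mu g(U+h). $$
As long as $\|h\|_X\le1$, we get $\|h\|_X\le\frac14\tau^{-M}(\delta_1+\|h\|_X^2)$ for an enlarged $M$. A continuity argument concludes the proof.
\end{proof}

Taking $\delta=0$ and $t_1=\tau\to0$ gives uniqueness in the class \eqref{BW}. The lemma also gives
$$ \limsup_{\theta'\to\theta}\|u^+_{\alpha,\theta'}-u^+_{\alpha,\theta}\|_{X([\tau,T])}=O(\tau^\infty), $$
which proves continuity in $\theta$. This finishes the proof of Proposition~\ref{prop:BW}. If all $u^+_{\alpha,\theta}$ exist on a longer interval $(0,T]$, then $M$ can be chosen independently of $\theta$ there too, because $\T^K$ is compact. \qed

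\section{Proof of Theorem~\ref{thm:main}}

We put
$$ \eps=\delta^{1/(n+3)}\sim\eps_k,\qquad\tau=\eps^\vartheta,\qquad m=|t|+\eps, $$
where $\vartheta>0$ is small and fixed. The exponents $C$ in the factors $\tau^{-C}$ below do not depend on $\vartheta$. We use Lemma~\ref{lem:stab} for $|t|\ge\tau$ and a modulation analysis for $|t|\le\tau$. In the latter region $O(m^\infty)=O(\eps^\infty)$. We omit the index $k$ when it is fixed.

\subsection{Proof of (i)}
Let $u^-=u^-_{\alpha,\theta}$ and $h=u^\delta-u^-$. By Lemma~\ref{lem:stab}, $u^\delta$ exists on $[-T,-\tau]$ and
\begin{equation}\label{outer}
 \|h\|_{X([-T,t])}\lesssim\delta|t|^{-M}\qquad(-T\le t\le-\tau).
\end{equation}
This proves (i).

\subsection{Proof of (ii) -- the decomposition}
By \eqref{epsk}, $D(Q)-c_D\rho$ is orthogonal to $Q$. So there is a real $\zeta\in\mathcal Y$ with $L_-\zeta=D(Q)-c_D\rho$. We add a real parameter $\beta_k$ to each bubble and set
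$$ \gamma_k=\delta\lambda_k^{-n},\qquad P_k=Q+\beta_k\rho+i\gamma_k\zeta,\qquad U_k=\cT_kP_k,\qquad U=z+\sum_kU_k . $$
The $K(2d+4)$ parameters are determined by
\begin{equation}\label{orth}
 u^\delta=U+r,\qquad\ip r{\cT_k\varphi}=0\quad\text{for all }\varphi\in\cN\text{ and all }k.
\end{equation}
Indeed, apply $\lambda\partial_\lambda$, $\lambda\partial_\xi$, $\partial_\phi$, $\partial_v$, $\partial_b$, $\partial_\beta$ to $U_k$. Up to $O(m)$, the results are the images under $\cT_k$ of a basis of $i\cN$. Since $\ip\cdot{i\,\cdot}$ is nondegenerate on $\cN$, the implicit function theorem applies as long as $m$ and $\|r\|_2$ are small and \eqref{boot} below holds. It gives parameters of class $C^1$. By \eqref{BW} and \eqref{outer}, at $t=-\tau$
\begin{equation}\label{init}
 \text{the parameters differ from those of $S_k$ by }O(\delta\tau^{-C}),\qquad|\beta_k|+\|r\|_*\lesssim\delta\tau^{-C}.
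\end{equation}

In case (A) we need $\beta_k(-\tau)$ more precisely.

\begin{lem}\label{lem:offset}
In case (A) there are $s_k\in\R$ such that $\beta_k(-\tau)=-c_D\delta\big((\alpha_k^2\tau)^{-1}+s_k+o(1)\big)$.
\end{lem}

\begin{proof}
Since $f'(S_k)iS_k=if(S_k)$, the equations for $h$ and $S_k$ give
$$ \frac d{dt}\ip h{S_k}=\ip{iN_{u^-}(h)+i(f'(u^-)-f'(S_k))h}{S_k}-\delta\ip{D(u^\delta)}{S_k}. $$
By \eqref{outer} and flatness, the right-hand side is $-\delta\ip{D(Q)}Q(\alpha_kt)^{-2}+O(\delta)$ on $[-T,-\tau]$. Thus
$$ F_\delta(t)=\delta^{-1}\ip h{S_k}+\frac{\ip{D(Q)}Q}{\alpha_k^2|t|} $$
is Lipschitz on this interval, uniformly in $\delta$. For fixed $t<0$, $h/\delta$ converges to the smooth solution $h_0$ of $i\partial_th_0+\Delta h_0+f'(u^-)h_0=-iD(u^-)$, $h_0(-T)=0$. This follows from Lemma~\ref{lem:lin} applied to $h/\delta-h_0$. Hence $F_\delta$ converges pointwise on $[-T,0)$, and the Lipschitz bound shows that $F_\delta(-\tau)$ converges.

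At $t=-\tau$, \eqref{orth} and \eqref{init} give $\ip r{S_k}=\ip r{S_k-\cT_kQ}=O(\delta^2\tau^{-C})$ and
$$ \ip{U_k-S_k}{S_k}=\tfrac12\big(\|P_k\|_2^2-\|Q\|_2^2-\|U_k-S_k\|_2^2\big)=\beta_k\ip\rho Q+O(\delta^2\tau^{-C}). $$
So $\ip h{S_k}=\beta_k\ip\rho Q+o(\delta)$. The claim follows because $c_D=\ip{D(Q)}Q/\ip\rho Q$.
\end{proof}

For a large constant $C_*$, let $[-\tau,t_*)$ with $t_*\le\tau$ be the maximal interval on which \eqref{orth} holds together with
\begin{equation}\label{boot}
\begin{gathered}
 C_*^{-1}m\le\lambda_k\le C_*m,\quad|b_k|\le C_*m,\quad|\beta_k|\le C_*\eps^2,\quad|v_k|/\lambda_k+|\xi_k-x_k|\le\eps,\\
 \|r\|_*\le\eps^{3/2},\qquad\|r\|_{L^{q_*}([-\tau,t];L^\infty)}\le1 .
\end{gathered}
\end{equation}
By \eqref{init}, $t_*>-\tau$. We will strictly improve each of these bounds for small $\delta$. Implicit constants may depend on $C_*$ unless we say otherwise.

\subsection{Proof of (ii) -- the modulation equations}
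By \eqref{boot}, $\gamma_k\lesssim\eps^3$. Let $e_6=\beta_s+c_D\gamma$, and let $|e|$ be the maximum of $|e_1|,\dots,|e_6|$ over all bubbles. We insert $U$ into \eqref{damped} and use \eqref{frame}. The terms of first order in $\beta$ and $\gamma$ cancel by the choice of $\rho$ and $\zeta$. We obtain, in $H^1$,
\begin{equation}\label{res}
\begin{aligned}
 \mathcal R&:=iU_t+\Delta U+f(U)+i\delta D(U)\\
 &\phantom{:}=\sum_k\lambda_k^{-2}\cT_k\big(\cM_kP_k+ie_{6,k}\rho+\Psi_k\big)+i\delta D(z)+O(\eps^\infty),
\end{aligned}
\end{equation}
where
$$ \Psi=-\gamma_s\zeta+\tfrac\beta4|y|^2(P-Q)+N_Q(P-Q)+i\gamma\big(e^{-i\Theta}D(e^{i\Theta}P)-D(Q)\big). $$
Here $\gamma_s=n\gamma(b-e_1)$. The last bracket equals $-i\nu(2\nabla\Theta\cdot\nabla Q+Q\Delta\Theta)+O(m^2)$, so its leading part contributes a real term to $\Psi$. Also $\Im N_Q(P-Q)=\gamma\zeta(|P|^p-Q^p)$. Therefore
\begin{equation}\label{Psi}
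 |\Psi|+|\nabla\Psi|\lesssim\eps^3(m+|e|)e^{-|y|/4},\qquad|\Im\Psi|\lesssim\eps^3m^2e^{-|y|/4}.
\end{equation}
The remainder satisfies
\begin{equation}\label{req}
 ir_t+(1-i\delta\nu)\Delta r+f'(U)r+N_U(r)+i\delta\mu\big(g(U+r)-g(U)\big)=-\mathcal R .
\end{equation}

Let $\psi=\cT_k^{-1}r$. By \eqref{boot} and Sobolev's inequality, $\|\psi\|_{L^l}\lesssim\eps^{3/2}m$ for $2\le l<\infty$. Apply $\lambda_k^2\cT_k^{-1}$ to \eqref{req} and pair with $i\varphi$, $\varphi\in\cN$, moving all spatial derivatives onto $\varphi$. By \eqref{orth}, $\ip{i\psi_s-L\psi}{i\varphi}=0$. The other linear terms carry a factor $O(\eps^2+|e|)$, and the nonlinear terms are $O(\eps^3m^2)$. Hence
$$ \ip{\cM Q+ie_6\rho+\Psi}{i\varphi}=O\big(\eps^{7/2}m+\eps^3m^2+m|e|\big). $$
The map $(e_1,\dots,e_6)\mapsto\cM Q+ie_6\rho$ is an isomorphism onto $\cN$. So \eqref{Psi} gives the first of the estimates
\begin{equation}\label{mod}
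 |e|\lesssim\eps^3m,\qquad|e_6|\lesssim\eps^3m^2+\eps^{7/2}m .
\end{equation}
For the second, take $\varphi=Q$ and note that $\ip{\cM Q}{iQ}=0$ and $\ip\Psi{iQ}=\int Q\Im\Psi$.

It follows that \eqref{H} holds. Since $(v/\lambda)_s=(e_4-\frac b2e_2)/\lambda$ and $\dot\xi=(2v+e_2)/\lambda$, we also get
\begin{equation}\label{vxi}
 |v_k|/\lambda_k+|\xi_k-x_k|\lesssim\eps^2 .
\end{equation}

\subsection{Proof of (ii) -- the reduced system}\label{sec:red}
Fix $k$ and set
\begin{equation}\label{scaled}
 s=\frac1{\alpha^2\tau}+\int_{-\tau}^t\frac{dt'}{\lambda^2},\qquad\sigma=\eps_ks,\qquad\tilde a=\frac{\eps_k}{\alpha\lambda},\qquad\tilde\pi=\frac b{\alpha\lambda},\qquad\tilde B=-\frac\beta{\eps_k^2}.
\end{equation}
By \eqref{epsk} and the definition of the $e_j$,
\begin{equation}\label{pert}
 \tilde a_s=\eps_k\tilde\pi-e_1\tilde a,\qquad\tilde\pi_s=-\eps_k\tilde B\tilde a+\frac{e_5+be_1}{\alpha\lambda},\qquad\tilde B_s=\eps_k\tilde a^n-\frac{e_6}{\eps_k^2}.
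\end{equation}
Since $ds\sim m^{-2}dt$, \eqref{mod} shows that the three error terms have absolute $s$-integrals $O(\eps^3)$, $O(\eps^2)$ and $O(\eps\tau+\eps^{3/2}|\log\eps|)$. All are $O(\eps\tau)$.

We compare with the solution $(a_\delta,B_\delta)$ of \eqref{ODE} in which the condition $B(0)=0$ is replaced by $B(0)=B_0$. In case (B) we take $B_0=0$. In case (A) we have $B_\delta=B_0+\sigma$, and we choose $B_0$ so that $B_\delta=\tilde B$ at $t=-\tau$. Then $B_0=\eps_k(s_k+o(1))$ by Lemma~\ref{lem:offset}. In case (A) the first zero $\sigma_\delta$ of $a_\delta$ is simple and depends smoothly on $B_0$. Thus in both cases
\begin{equation}\label{zero}
 \sigma_\delta=\sigma_*+\eps_k(\omega_k+o(1)),\qquad a_\delta'(\sigma_\delta)=-\kappa+O(\eps),
\end{equation}
where $\omega_k$ is a constant multiple of $s_k$ in case (A) and $\omega_k=0$ in case (B).

At $t=-\tau$ we have $\sigma\sim\eps/\tau$. By \eqref{init}, the triples $(\tilde a,\tilde\pi,\tilde B)$ and $(a_\delta,a_\delta',B_\delta)$ differ there by $O(\eps\tau)$. In case (B) this uses that $\tilde B$ and $B_\delta$ are $O(\eps^{1+n}\tau^{-C})$ with $n>0$. For $n>0$ we have $|\tilde a^n-a_\delta^n|\lesssim(1+a_\delta^{n-1})|\tilde a-a_\delta|$, and $a_\delta^{n-1}$ is integrable on $(0,\sigma_\delta)$. So Gronwall's lemma gives, while $\sigma<\sigma_\delta$,
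\begin{equation}\label{close}
 |\tilde a-a_\delta|+|\tilde\pi-a_\delta'|+|\tilde B-B_\delta|\le C\eps\tau\le\eps\tau^{1/2}.
\end{equation}
As $\tilde a\gtrsim\eps/\tau$, we conclude that $\sigma$ never reaches $\sigma_\delta$ and that $a_\delta=(1+o(1))\tilde a$.

In the rest of this subsection the constants do not depend on $C_*$, provided $\delta$ is small. By \eqref{close},
$$ \lambda\gtrsim\eps,\qquad|b|\lesssim\lambda,\qquad|\beta|\lesssim\eps^2,\qquad\dot\lambda=\frac{e_1-b}\lambda=-\alpha a_\delta'(\sigma)+O(\eps). $$
Before the maximum of $a_\delta$ we have $a_\delta'=1+O(a_\delta^2)$, and after it $a_\delta'=-\kappa+O(\eps+a_\delta^2)$. Furthermore $\int a_\delta^2\,dt\lesssim\eps^2\int\lambda^{-2}dt\lesssim\eps$. Hence $\lambda=-\alpha t+O(\eps)$ before the maximum. At the maximum $\lambda\sim\eps$, so it can only be reached at a time $t=O(\eps)$. Afterwards $\lambda=\kappa\alpha t+O(\eps)$. Writing $\bar\kappa=1$ for $t<0$ and $\bar\kappa=\kappa$ for $t>0$, we have shown
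\begin{equation}\label{lam}
 \lambda=\bar\kappa\alpha|t|+O(\eps),\qquad\lambda\sim m,\qquad\dot\lambda=\bar\kappa\alpha\operatorname{sign}t+O(\eps+\eps^2m^{-2}).
\end{equation}
Together with \eqref{vxi}, this improves the first line of \eqref{boot} if $C_*$ is large. It also shows that \eqref{H2} holds for $|t|\ge C_2\eps$, with a large fixed $C_2$.

\subsection{Proof of (ii) -- the remainder}
We write \eqref{req} in the form \eqref{lin}. By \eqref{res}, \eqref{Psi} and \eqref{mod}, $\|\mathcal R\|_*\lesssim\eps^3m^{-2}$. Since $P_k-Q=O(\eps^2)$ and $z$ is flat, we have
$$ |f'(U)-V|+m|\nabla(f'(U)-V)|\lesssim1,\qquad|U|+m|\nabla U|\lesssim m^{-d/2}. $$
Moreover $\delta m^{-dq/2}\le\eps$. The chain rule now gives
$$ \|G\|_*\lesssim\eps^3m^{-2}+A(t)\|r\|_*,\qquad A=1+m^{-2+d/2}\|r\|_\infty+\|r\|_\infty^p+\|r\|_\infty^q . $$
By H\"older's inequality,
$$ \int m^{-2+d/2}\|r\|_\infty\,dt\lesssim\eps^{-1/2}\|r\|_{L^{q_*}L^\infty}. $$
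So \eqref{boot} gives $\int\|G\|_{H^1}dt\lesssim\eps$. Also $\int\|Vr\|_{H^1}dt\lesssim\int m^{-2}\|r\|_*\,dt\lesssim\eps^{1/2}$. Hence \eqref{Str} yields $\|r\|_{L^{q_*}L^\infty}\lesssim\eps^{1/2}$. This improves the last bound in \eqref{boot} and shows that $\int A\,dt\lesssim1$.

By \eqref{orth} we have $\Pi=0$, and so $J\sim\|r\|_*^2$. We apply Lemma~\ref{lem:energy} on three consecutive intervals. For $t\le-C_2\eps$, \eqref{sharp} and \eqref{init} give
$$ |t|^{1+\eta}\|r(t)\|_*\lesssim\delta\tau^{-C}+\eps^3\int_{-\tau}^t|t'|^{\eta-1}dt'\lesssim\eps^3\tau^{-C}. $$
For $|t|\le C_2\eps$, the first estimate of the lemma loses only a constant factor. So $\|r\|_*\lesssim\eps^{2-\eta}\tau^{-C}$ for $t\le C_2\eps$. For $t\ge C_2\eps$, \eqref{sharp} gives
$$ \|r(t)\|_*\lesssim(t/\eps)^\eta\big(\eps^{2-\eta}\tau^{-C}+\eps^2\big)\lesssim\eps^{2-2\eta}\tau^{-C}. $$
Because $\eta<\frac14$, the right-hand side is $o(\eps^{3/2})$ if $\vartheta$ is small. All bounds in \eqref{boot} are now improved. Hence $t_*=\tau$, the solution exists up to $t=\tau$, and the estimates above hold on $[-\tau,\tau]$.

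\subsection{Proof of (ii) -- the outgoing solution}
At $t=\tau$, \eqref{close} and \eqref{lam} give $\lambda=\kappa\alpha\tau+O(\eps)$ and $b=-\kappa^2\alpha^2\tau+O(\eps)$. Define $\hat\theta_k=\phi_k(\tau)+(\kappa^2\alpha_k^2\tau)^{-1}$. By \eqref{BW}, \eqref{boot} and \eqref{vxi},
$$ \|u^\delta(\tau)-u^+_{\kappa\alpha,\hat\theta}(\tau)\|_{H^1}\lesssim\eps\tau^{-2}. $$
For small $\vartheta$, Lemma~\ref{lem:stab} shows that $u^\delta$ exists on $[\tau,T]$ and that $\|u^\delta-u^+_{\kappa\alpha,\hat\theta}\|_{X([\tau,T])}\to0$.

It remains to compute $\hat\theta$. By \eqref{mod} and \eqref{vxi}, $\int|\phi_s-1|\,ds=o(1)$. So \eqref{init} gives $\phi_k(\tau)=\theta_k+s(\tau)+o(1)$. At $t=\tau$ we have two expressions for $a_\delta$, namely
$$ a_\delta(\sigma)=\kappa(\sigma_\delta-\sigma)\big(1+O(\eps+\eps^2\tau^{-2})\big),\qquad a_\delta(\sigma)=\eps_k\Big(\frac1{\kappa\alpha^2\tau}+O(\eps\tau^{-2}+\tau^{1/2})\Big). $$
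The first comes from \eqref{zero}, and the second from \eqref{close} and \eqref{lam}. Comparing them gives $s(\tau)=\sigma_\delta/\eps_k-(\kappa^2\alpha^2\tau)^{-1}+o(1)$. By \eqref{zero}, $\hat\theta=\theta^\delta+o(1)$. Since $u^+_{\kappa\alpha,\theta'}$ is uniformly continuous in $\theta'\in\T^K$, (ii) follows.

\subsection{Proof of (iii)}
By \eqref{epsk},
$$ \theta^\delta=\theta+\omega+\sigma_*(c_D\delta)^{-1/(n+3)}\big(\alpha_k^{-n/(n+3)}\big)_{k=1}^K . $$
Every half-line of a one-parameter subgroup of $\T^K$ is dense in the closure of that subgroup. So the accumulation points of $\theta^\delta$ form the set $\theta+\omega+\mathcal G$. The map $\theta'\mapsto u^+_{\kappa\alpha,\theta'}$ is continuous, and it is injective by \eqref{BW}. Thus (iii) follows from (ii). \qed

\section{Proof of Theorem~\ref{thm:high}}\label{sec:high}

Here we use exact identities in place of linearization. Let $\Sigma=\{u\in H^1:|x|u\in L^2\}$. Both nonlinearities are energy-subcritical, so the standard local theory \cite[Chapters 4--6]{Caz} applies. The solution $u=u^\delta$ is radial, stays in $H^2\cap\Sigma$, depends continuously on $\delta$ in $\Sigma$, and exists as long as it is bounded in $H^1$.

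\subsection{Moment identities}
Let $J_0=\|yQ\|_2^2$, and define $\lambda$, $b$ and the function $v$ by
$$ \lambda^2=\frac{\|xu\|_2^2}{J_0},\qquad b=-\frac2{J_0}\Im\int\bar u\,x\cdot\nabla u,\qquad u=\lambda^{-d/2}e^{-ib|y|^2/4}v(y),\quad y=\frac x\lambda . $$
Then $\|yv\|_2^2=J_0$ and $\int y\cdot j=0$, where $j=\Im(\bar v\nabla v)$. At $t=-T$, $v$ is $Q$ times a constant phase. Put $\gamma=\delta\lambda^{-n}$ and
\begin{gather*}
 \fm=\|Q\|_2^2-\|v\|_2^2,\qquad\cC=E(v)=\lambda^2E(u)-\tfrac18J_0b^2,\qquad\Gamma=\frac{\|\nabla v\|_2^2}{\|\nabla Q\|_2^2},\\
 I=\int|v|^{q+2},\qquad I_y=\int|y|^2|v|^{q+2},\qquad\cD=\int|v|^{q-2}|j|^2 .
\end{gather*}
The quantity $\cC$ is the conformal invariant: it is conserved when $\delta=0$. The identities for mass, energy and the virial become, with $\partial_s=\lambda^2\partial_t$,
\begin{equation}\label{moments}
\begin{gathered}
 \fm_s=2\gamma I,\qquad e_1:=\frac{\lambda_s}\lambda+b=-\frac{\gamma I_y}{J_0},\qquad\cC_s=2e_1\cC-\gamma\ip{E'(v)}{g(v)},\\
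 \beta:=b_s+b^2-2be_1=-\frac{8\cC}{J_0}+\frac{4\gamma}{J_0}\int|v|^qy\cdot j .
\end{gathered}
\end{equation}
In particular $\fm>0$ for $t>-T$. The sharp Gagliardo--Nirenberg inequality \cite{W83} states that
$$ E(v)\ge\tfrac12\|\nabla v\|_2^2\big(1-(\|v\|_2/\|Q\|_2)^{4/d}\big). $$
Since $\|\nabla Q\|_2^2=\frac d2\|Q\|_2^2$ and $1-(1-x)^{2/d}\ge\frac2dx$ for $0\le x\le1$, it implies
\begin{equation}\label{GN}
 \Gamma\le G:=2\cC/\fm .
\end{equation}

\subsection{Almost monotonicity of $G$}

\begin{lem}\label{lem:mono}
As long as $\fm$ is small, we have $\int\gamma(1+\cD)\,ds\lesssim\fm$ and $I_y\lesssim1$. Moreover $G\to1$ and $\inf_\phi\|v-e^{i\phi}Q\|_\Sigma\to0$ as $\fm\to0$, uniformly in $\delta$ and $t$.
\end{lem}

\begin{proof}
We work on the maximal initial interval on which $\Gamma\le2$ and $\ell:=\fm+\cC$ is small. The uncertainty principle gives $\Gamma\gtrsim1$. With $Q_\Gamma=\Gamma^{d/4}Q(\Gamma^{1/2}\,\cdot)$ we claim that
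\begin{equation}\label{near}
 \inf_\phi\|v-e^{i\phi}Q_\Gamma\|_{H^1}\lesssim\ell^{1/2}.
\end{equation}
By the variational characterization of $Q$ and the compactness of radial minimizing sequences \cite{W83,Kw}, the left-hand side tends to $0$ as $\ell\to0$. So after adjusting phase and scale, $v$ becomes $Q+\psi$ with $\psi$ small, radial and orthogonal to $|y|^2Q$ and $i\rho$. Expanding the mass and $E+\frac12\|\cdot\|_2^2$ at $Q$ gives
$$ |\ip\psi Q|\le\fm+\|\psi\|_2^2,\qquad\ip{L\psi}\psi\le C\cC+o(\|\psi\|_{H^1}^2). $$
Now \eqref{coer} yields $\|\psi\|_{H^1}^2\lesssim\ell$. The chosen scale agrees with that of $Q_\Gamma$ up to $O(\|\psi\|_{H^1})$, and \eqref{near} follows. In particular $I\sim1$. Radial functions that are bounded in $H^1$ are uniformly bounded on $|y|\ge1$, so $I_y\lesssim1$.

Put $W=|v|^{1+q/2}$, $W_0=Q_\Gamma^{1+q/2}$ and $c_q=(q+1)/(1+q/2)^2$. Integration by parts gives
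$$ -\ip{E'(v)}{g(v)}=\int|v|^pW^2-c_q\|\nabla W\|_2^2-\cD . $$
For $v=Q_\Gamma$ this equals $\Gamma\|Q_\Gamma\|_{q+2}^{q+2}$, because $E'(Q_\Gamma)=-\Gamma Q_\Gamma$. With $c_1=\frac12\min\{1,p\}$, \eqref{near} implies
$$ \|W-W_0\|_2\lesssim\ell^{1/2},\qquad\big\||v|^p-Q_\Gamma^p\big\|_{d/2}\lesssim\ell^{c_1}. $$
Hence, by H\"older's and Sobolev's inequalities,
\begin{align*}
 \int|v|^pW^2&\le\int Q_\Gamma^pW_0^2+C\ell^{c_1}\big(1+\|\nabla(W-W_0)\|_2^2\big),\\
 \|\nabla W\|_2^2&=\|\nabla W_0\|_2^2-2\ip{\Delta W_0}{W-W_0}+\|\nabla(W-W_0)\|_2^2 .
\end{align*}
For small $\ell$ the gradient term is absorbed, and we get $-\ip{E'(v)}{g(v)}\le\Gamma I+C\ell^{c_1}-\cD$. Since $e_1\cC\le0$, \eqref{moments} gives
\begin{equation}\label{key}
 2\cC_s\le(\Gamma+C\ell^{c_1})\fm_s-2\gamma\cD .
\end{equation}

Integrating \eqref{key} shows that $\cC+\int\gamma\cD\,ds\lesssim\fm$ and that $\limsup G\le1$ as $t\downarrow-T$. Also $\int\gamma\,ds\lesssim\fm$, because $I\sim1$. Combining \eqref{key} with \eqref{GN}, we find
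$$ G_s\le(\Gamma-G+C\fm^{c_1})\frac{\fm_s}\fm\le C\fm^{c_1-1}\fm_s,\qquad\text{so that}\qquad\Gamma\le G\le1+C\fm^{c_1}. $$
Thus our working assumptions persist while $\fm$ is small. Finally, $\|yQ_\Gamma\|_2^2=J_0/\Gamma$ and $\|yv\|_2^2=J_0$. So \eqref{near} and Fatou's lemma give $\liminf\Gamma\ge1$ as $\fm\to0$. Hence $\Gamma\to1$, $G\to1$, and $v\to Q$ in $H^1$ up to phases. The equality $\|yv\|_2=\|yQ\|_2$ upgrades this to convergence in $\Sigma$.
\end{proof}

\subsection{The limit $\delta\to0$}
Put $\eps=(c_D\alpha^n\delta)^{1/(n+3)}$. Define $s,\sigma,\tilde a,\tilde\pi$ as in \eqref{scaled}, with $T$ in place of $\tau$ and $\eps$ in place of $\eps_k$, and let $\tilde B=4\fm/(J_0\eps^2)$. The integral in the formula for $\beta$ is at most $(\cD I_y)^{1/2}$ in absolute value. So \eqref{moments} becomes
$$ \tilde a_s=\eps\tilde\pi+O(\gamma\tilde a),\qquad\tilde\pi_s=-\eps G\tilde B\tilde a+O\Big(\gamma|\tilde\pi|+\frac{\gamma\cD^{1/2}\tilde a}\eps\Big),\qquad\tilde B_s=\frac{\eps\tilde a^nI}{\|Q\|_{q+2}^{q+2}}. $$
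Initially $\sigma=\tilde a=O(\eps)$, $\tilde\pi=1$ and $\tilde B=0$. As long as $\tilde a,\tilde\pi,\tilde B$ stay bounded, we have $\fm\lesssim\eps^2$. Then Lemma~\ref{lem:mono} shows that $G=1+o(1)$, that $I=\|Q\|_{q+2}^{q+2}+o(1)$, and that the error terms have absolute integrals $O(\eps)$.

Gronwall's lemma, applied as for \eqref{close}, gives $(\tilde a,\tilde\pi,\tilde B)=(a,a',B)+o(1)$ for $\sigma\le\sigma_*$. Since $\tilde a>0$ and $\tilde\pi$ is close to $-\kappa$ near $\sigma_*$, the variable $\sigma$ can exceed $\sigma_*$ only by $o(1)$. So the three functions do stay bounded. In particular $\lambda\gtrsim\eps$ and $|b|\lesssim\lambda$, which bounds $u$ in $H^1$ for fixed $\delta$. Hence $u$ exists on $[-T,T]$.

We have $\dot\lambda=-\alpha\tilde\pi+o(1)$. Before the maximum of $a$, $\tilde\pi=1+O(\tilde a^2)+o(1)$, and after it $\tilde\pi=-\kappa+O(\tilde a^2)+o(1)$. Since $\int\tilde a^2dt\lesssim\eps$, the argument leading to \eqref{lam} gives $\lambda=\bar\kappa\alpha|t|+o(1)$. It follows that $b\to-\bar\kappa^2\alpha^2t$ locally uniformly for $t\ne0$, and that $\sigma(T)\to\sigma_*$.

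It remains to find the phase. By Lemma~\ref{lem:mono}, $\int vQ$ does not vanish. Let $\phi$ be its continuous argument with $\phi(-T)=1/(\alpha^2T)$. Then $\phi$ is continuous in $(t,\delta)$, and $v-e^{i\phi}Q\to0$ in $\Sigma$, uniformly on $[-T,T]$. By \eqref{frame},
$$ iv_s+\Delta v+f(v)+i\gamma g(v)+\tfrac\beta4|y|^2v-ie_1\Lambda v=0 . $$
Multiplying by $Q$ and integrating gives $\phi_s=1+o(1)+O(\gamma\cD^{1/2})$. The last term has integral $O(\eps^2)$. Hence $\phi(T)=(\sigma_*+o(1))/\eps$. Moreover, on compact subsets of $[-T,0)$ and of $(0,T]$, the function $\phi+(\bar\kappa^2\alpha^2t)^{-1}$ is constant up to $o(1)$. The assertions follow with $\theta^\delta=\phi(T)+(\kappa^2\alpha^2T)^{-1}$. This function is continuous and tends to infinity as $\delta\to0$, so it takes every value modulo $2\pi$ along some sequence $\delta\to0$. \qed

\end{document}
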